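\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dimh}{\dim_{\calH}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Vt}{\widetilde{V}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ex}{Ex}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
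\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{outline}{Outline of the paper}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Free boundary Allen--Cahn minimal hypersurfaces]
{Regularity and index of free boundary\\ Allen--Cahn minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Parise and Sarnataro have shown that solutions of the Allen--Cahn equation
with Neumann boundary condition and bounded energy converge to an integral
varifold that is stationary with free boundary. The regularity of this varifold
at the boundary has been the missing step in the Allen--Cahn min-max theory for
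manifolds with boundary. We prove that in every dimension $n+1\ge3$, if the
solutions have Morse index at most $k$, then the limit is a smooth free boundary
minimal hypersurface outside a closed set of Hausdorff dimension at most $n-7$.
Nothing is assumed about the curvature of the boundary or the multiplicity of
the limit. We also bound the Jacobi spectrum of the hypersurface from below. In
particular its Morse index is at most $k$, even for variations that move the set
where it touches the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Every compact Riemannian manifold with boundary $M$ of dimension $n+1\ge3$
contains a free boundary minimal hypersurface whose singular set has Hausdorff
dimension at most $n-7$. For $n\le6$ this is a theorem of Li and
Zhou~\cite{LZ21}, who adapted the Almgren--Pitts min-max method~\cite{Pit81}.
The general case is recent work of Bellettini, Li, Parise and
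Sarnataro~\cite{BLPS26}, and rests on a boundary version of the Schoen--Simon
theory~\cite{SS81}. In general such a hypersurface may not only end on $\pd M$,
but also be tangent to it along a \emph{touching set}.

On closed manifolds there is a second route to minimal hypersurfaces, through the
Allen--Cahn equation. Hutchinson and Tonegawa~\cite{HT00} proved that solutions
of bounded energy concentrate on a stationary integral varifold. For stable
solutions this varifold is regular outside a set of codimension seven, by
Tonegawa~\cite{Ton05}, Wickramasekera~\cite{Wic14} and
Tonegawa--Wickramasekera~\cite{TW12}. Guaraco~\cite{Gua18} and
Gaspar--Guaraco~\cite{GG18} produced solutions of bounded index by min-max
methods, to which the regularity extends. Finally Hiesmayr~\cite{Hie18} and
Gaspar~\cite{Gas20} showed that the index bound passes to the limit.

When $M$ has a boundary the corresponding problem is
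\begin{equation}\label{eq:AC}
\eps^2\Delta u=W'(u)\ \text{ in } M,\qquad \pd_Nu=0\ \text{ on }\pd M,
\end{equation}
where $W$ is a double-well potential and $N$ is the outward unit normal. Li,
Parise and Sarnataro~\cite{LPS24} proved that the limit interface $V$ is integral
up to the boundary and stationary with free boundary. Without an index bound it
need not be minimal: Malchiodi, Ni and Wei~\cite{MNW07} found solutions in a ball
for which $V$ is a multiple of the boundary sphere. For stable solutions, Li,
Parise and Sarnataro~\cite{LPS26} have recently shown that $V$ is a curvature
varifold with boundary, that its first variation is singular with respect to
$\norm V$, and that it has no classical tangent cones outside an
$\calH^{n-1}$-null set. The optimal regularity of $V$ at $\pd M$ is left open
there. It does not follow from~\cite{BLPS26}, where the singular set is assumed
to be small from the outset. We settle this problem, and obtain the following
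consequence.

\begin{cor*}
Let $M$ be a compact Riemannian manifold with boundary of dimension $n+1\ge3$.
For every $p\ge1$, the $p$-parameter min-max solutions of \eqref{eq:AC} converge
along a subsequence to a non-zero varifold $V$ with $\dimh\sing V\le n-7$. Its
regular part is a free boundary minimal hypersurface of Morse index at most~$p$.
\end{cor*}

For $n\le6$, Guang, Li, Wang and Zhou~\cite{GLWZ21} bounded the index of the
Almgren--Pitts hypersurfaces with respect to variations supported away from the
touching set. Our bound holds in all dimensions and for all normal variations. It
comes from the following comparison between the eigenvalues $\lambda_p$ of the
Jacobi form of $V$ and the Neumann eigenvalues $\lambda_p^i$ of the operators
$-\Delta+\eps_i^{-2}W''(u_i)$.

\begin{thm*}
Let $M$ be as above, and let $V$ be the limit interface of solutions $u_i$ of
\eqref{eq:AC} with $\eps_i\to0$, bounded energy and $\ind u_i\le k$. Then
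\begin{enumerate}[label=\textup{(\roman*)}]
\item $V$ is a smooth free boundary minimal hypersurface with integer
multiplicities outside a closed set of dimension at most $n-7$, which is empty if
$n\le6$;
\item $\lambda_p\ge\limsup_{i\to\infty}\lambda_p^i$ for all $p$, and the Morse
index of $\reg V$ is at most $k$.
\end{enumerate}
\end{thm*}

\begin{rem*}
Li, Parise and Sarnataro announce in~\cite{LPS26} a forthcoming approach to the
regularity of $V$, through a free boundary version of the theory
in~\cite{Wic14}. An approach for $n+1\le4$ through curvature estimates is
announced in~\cite{DDPS26}. To our knowledge neither has been completed in print.
Our proof needs no boundary sheeting theorem. It uses only the interior results
of~\cite{Wic14} and the multiplicity one theorem of Gr\"uter and
Jost~\cite{GJ86}.
\end{rem*}

We start from the method of Hiesmayr~\cite{Hie18}, which builds
on~\cite{SZ98,Ton05}. Testing the second variation with $\abs{\nabla u}\phi$
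bounds the curvature of the level sets in $L^2$, and this bound survives in the
limit. An index bound gives stability away from points, which have zero capacity.
We apply this method to \emph{all blow-ups of $V$ along $\pd M$}. The reason is
that the double of $M$ has only a Lipschitz metric, whereas a blow-up can be
reflected to a stable varifold in $\RR^{n+1}$, to which~\cite{Wic14} applies. By
compactness, flatness of $V$ at one scale then persists at all smaller scales.
Where $V$ is flat and orthogonal to $\pd M$, we split it into sheets of
multiplicity one which are separately stationary. Where it is flat and tangent to
$\pd M$, we show that the energy of the solutions on $\pd M$ vanishes in the
limit, so that $V$ is stationary and stable across $\pd M$. This vanishing also
lets us use the inner variations of Le~\cite{Le11} and Gaspar~\cite{Gas20} with
vector fields that are not tangent to $\pd M$, which gives (ii). (Le and
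Sternberg~\cite{LS19} applied inner variations to the Neumann problem in
Euclidean domains, assuming that the limit is regular.)

\begin{outline}
Section~\ref{sec:statement} fixes the notation, quotes the results that we use
and states Theorem~A. Section~\ref{sec:prelim} contains the estimates for the
solutions and the analysis of the blow-ups. Theorem~A is proved in
Section~\ref{sec:proof}. The two appendices adapt arguments of Tonegawa and of
Tonegawa--Wickramasekera. Boundary versions of both also appear in~\cite{LPS26};
we prove the forms that we need.
\end{outline}

\section{Free boundary varifolds, stability and the main theorem}
\label{sec:statement}

Throughout, $n\ge2$ and $(M^{n+1},g)$ is a compact connected manifold with smooth
boundary, regarded as a domain in a closed manifold $\Mh$. We write $t$ for the
distance to $\pd M$, so that $N=-\nabla t$ on $\pd M$, and
$\II(X,Y)=\nabla_XN\cdot Y$. A set of dimension at most $n-7$ is understood to be
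empty if $n\le6$.

\subsection{Varifolds with free boundary}
All varifolds are $n$-dimensional, and $\abs\Sigma$ is the varifold of
multiplicity one on $\Sigma$; see~\cite{Sim83} for the basic theory. A varifold
$V$ supported in $M$ is \emph{stationary with free boundary} if $\delta V(X)=0$
for every vector field $X$ tangent to $\pd M$. By the monotonicity
formula~\cite{GJ86,GLZ20}, $r^{-n}\norm V(B_r(y))$ then has a limit as $r\to0$
for every $y\in\pd M$, and
\begin{equation}\label{eq:mass}
\norm V(B_r(y))\le\Lambda r^n
\end{equation}
with $\Lambda$ independent of $y$ and $r$.

Near $\pd M$, let $\gamma(x,S)$ be the length of the projection of $\nabla t(x)$
onto the hyperplane $S$. For small $\rho$,
\begin{equation}\label{eq:layer}
\int_{\{t\le\rho\}}\gamma^2\dd V\le C\rho .
\end{equation}
To see this take $X=f(t)\nabla t$, multiplied by a fixed cutoff in $t$, where $f$
is non-decreasing, $f(s)=s$ on $[0,\rho]$ and $f\le2\rho$.

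\begin{defn}\label{def:reg}
A point $x\in\spt\norm V$ is \emph{regular} if near $x$ we have
$V=\theta\abs\Sigma$, where $\theta\in\NN$ and $\Sigma\subset M$ is a smooth
embedded minimal hypersurface such that either
\begin{enumerate}[label=(\alph*)]
\item $\Sigma$ has no boundary (it may touch $\pd M$), or
\item $x\in\pd\Sigma=\Sigma\cap\pd M$, and $\Sigma$ meets $\pd M$ orthogonally.
\end{enumerate}
The regular points form $\reg V$, and $\sing V=\spt\norm V\setminus\reg V$.
\end{defn}

Thus $\reg V$ is almost properly embedded in the sense of~\cite{LZ21}. In a
manifold without boundary only (a) occurs.

For $y\in\pd M$, an orthonormal basis of $T_y\pd M$ determines a Fermi chart
$\Phi_y(\xi,t)=\exp_{\exp^{\pd M}_y\xi}(-tN)$, defined near the origin of
$\RR^{n+1}_+=\{t\ge0\}$. Let $V_{y,r}$ be the varifold $V$ read in the chart
$\Phi_y(r\,\cdot)$, with its weight multiplied by $r^{-n}$. The metric $r^{-2}g$
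in this chart converges smoothly to the Euclidean metric as $r\to0$, uniformly in
$y$. We call the hyperplane $\{t=0\}$ \emph{horizontal}, and a hyperplane
containing $\pd_t$ \emph{vertical}.

\begin{thm}[\cite{GJ86}]\label{thm:GJ}
Let $Z_j$ be integral varifolds in $B_1\cap\RR^{n+1}_+$ with
$0\in\spt\norm{Z_j}$, stationary with free boundary for the metrics $r_j^{-2}g$,
where $r_j\to0$. If $Z_j$ converges to a vertical half-hyperplane of multiplicity
one, then for large $j$ the origin is a regular point of $Z_j$, of type
\textup{(b)}.
\end{thm}

The theorem is proved in~\cite{GJ86} for Euclidean varifolds of any codimension
with mean curvature in $L^p$. One reduces to this case by embedding $\Mh$
isometrically, and taking as barrier the preimage of $\pd M$ under the nearest
point projection to $\Mh$. Elliptic regularity improves $C^{1,\alpha}$ to
$C^\infty$.

\subsection{Stability and the Jacobi form}
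Let $Z$ be a stationary integral varifold in a manifold without boundary. A
\emph{junction} is a sum of half-hyperplanes with a common boundary that do not
all lie in one hyperplane. We call $Z$ \emph{admissible} if none of its tangent
cones is a junction, and
\begin{equation}\label{eq:stable}
\int(\abs A^2+\Ric(\nu,\nu))\phi^2\dd\norm Z\le\int\abs{\nabla^Z\phi}^2\dd\norm Z
\quad\text{for all }\phi\in C^1_c(\reg Z).
\end{equation}
Here $\nu$ is a unit normal and $A$ the second fundamental form of $\reg Z$. As
$n\ge2$, points have zero capacity, so it suffices to check \eqref{eq:stable} for
functions that vanish near a given point.

\begin{thm}[\cite{Wic14,SS81}]\label{thm:Wic}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $Z$ is admissible, then $\dimh\sing Z\le n-7$.
\item Let $Z_j$ be admissible for metrics that converge smoothly, and let
$Z_j\to Z$. Then $Z$ is admissible. Near each point of $\reg Z$ and for large
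$j$, $\spt\norm{Z_j}$ is a union of disjoint graphs converging smoothly to
$\reg Z$.
\end{enumerate}
\end{thm}

In particular, an admissible varifold is regular at every point where some
tangent cone is supported on a hyperplane.

Now let $V$ be stationary with free boundary in $M$, and let $\Sigma=\reg V$ have
multiplicity $\theta$. For a smooth section $X$ of the normal bundle with compact
support in $\Sigma$, the \emph{Jacobi form} is
\[
B_V(X)=\int_\Sigma\big(\abs{\nabla^\perp X}^2-\abs A^2\abs X^2-\Ric(X,X)\big)\dd\norm V
-\int_{\pd\Sigma}\II(X,X)\,\theta\dd\calH^{n-1}.
\]
The section need not vanish on $\pd\Sigma$ or on the touching set. For relatively
open $U\subset M$ put
\[
\lambda_p(U)=\inf_{\dim S=p}\ \max_{X\in S\setminus\{0\}}
\frac{B_V(X)}{\int\abs X^2\dd\norm V},
\]
where $S$ runs over spaces of sections supported in $U\cap\Sigma$. The
\emph{Morse index} $\ind B_V$ is the number of negative $\lambda_p(M)$. As
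$\theta$ is locally constant, it does not affect these numbers.

\subsection{The main theorem}
The potential $W\ge0$ is smooth and even, its critical points are $0$ and $\pm1$,
and $W(\pm1)=0$, $W''(0)<0$, while $W''$ has a positive lower bound outside a
compact subinterval of $(-1,1)$. After rescaling $W$ and $\eps$ we may assume
that $\int_{-1}^1\sqrt{2W}=1$. We consider $\eps_i\to0$ and $u_i\in C^\infty(M)$
such that:
\begin{enumerate}[label=(\Alph*)]
\item $u_i$ solves \eqref{eq:AC} with $\eps=\eps_i$;
\item $\int_Me_i\le E_0$, where
$e_i=\eps_i\abs{\nabla u_i}^2/2+W(u_i)/\eps_i$;
\item the form
$Q_i(\psi)=\int_M\eps_i\abs{\nabla\psi}^2+\eps_i^{-1}W''(u_i)\psi^2$
has index at most $k$ on $H^1(M)$.
\end{enumerate}
Discarding the constants $\pm1$, we have $\abs{u_i}<1$ by the maximum principle.
Let $\lambda_p^i(U)$ be the $p$-th min-max value of $Q_i(\psi)/(\eps_i\int\psi^2)$
over functions with compact support in $U$. We say that $(u_i)$ is
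\emph{eventually stable} in a relatively open set $G\subset M$ if there is a
subsequence such that, for every compact $K\subset G$ and all large $i$,
$Q_i\ge0$ on functions supported in $K$.

Put $\mu_i=\eps_i\abs{\nabla u_i}^2\dd\calH^{n+1}$, let
$\nu_i=\nabla u_i/\abs{\nabla u_i}$ where this is defined, and define varifolds by
$V^i(\phi)=\int\phi(x,\nu_i^\perp)\dd\mu_i$.

\begin{thm}\label{thm:known}
Assume \textup{(A)--(C)}. After passing to a subsequence, $V^i\to V$ and:
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{\cite{LPS24}} $V$ is an integral varifold in $\Mh$, stationary with
free boundary in $M$, and the discrepancy
$\eps_i\abs{\nabla u_i}^2/2-W(u_i)/\eps_i$ tends to zero in $L^1(M)$.
\item \textup{\cite{Ton05,TW12,Gua18,Hie18}}
$\dimh(\sing V\setminus\pd M)\le n-7$, and $V$ is admissible in every open subset
of $M\setminus\pd M$ in which $(u_i)$ is eventually stable.
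\end{enumerate}
\end{thm}

\begin{thmA}
Let $(u_i)$ satisfy \textup{(A)--(C)}, and let $V^i\to V$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dimh\sing V\le n-7$;
\item $\lambda_p(U)\ge\limsup_{i\to\infty}\lambda_p^i(U)$ for all $p$ and all
relatively open $U\subset M$. In particular $\ind B_V\le k$.
\end{enumerate}
\end{thmA}

\begin{corB}
There is $C=C(M)$ such that for every $p\ge1$ the $p$-parameter min-max solutions
of \eqref{eq:AC} have a limit $V$ with $\dimh\sing V\le n-7$, $\ind B_V\le p$ and
$C^{-1}p^{1/(n+1)}\le\norm V(M)\le Cp^{1/(n+1)}$.
\end{corB}

If $\pd M$ is strictly mean convex, then the maximum principle excludes touching
points, and $\reg V$ is properly embedded.

\section{Preliminary results}\label{sec:prelim}

From now on $(u_i)$ and $V$ are as in Theorem~A. We often drop the index $i$.

\subsection{Stability and curvature bounds}
Let $\beta_i$ be the measure $e_i\dd\calH^n$ on $\pd M$. Multiplying
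\eqref{eq:AC} by $X\cdot\nabla u$ and integrating gives
\begin{equation}\label{eq:stress}
\int_M\big(e\Div X-\eps\,\nabla_{\nabla u}X\cdot\nabla u\big)
=\int_{\pd M}X\cdot N\dd\beta_i
\end{equation}
for every vector field $X$. Taking a multiple of an extension of $N$, we get
\begin{equation}\label{eq:trace}
\beta_i(\phi)\le C\int_M(\phi+\abs{\nabla\phi})\,e_i\quad\text{for }\phi\ge0.
\end{equation}
We pass to a subsequence with $\beta_i\rightharpoonup\beta$. By
\eqref{eq:stress}, \eqref{eq:trace} and \eqref{eq:mass},
\begin{equation}\label{eq:beta}
\delta V(X)=\int_{\pd M}X\cdot N\dd\beta,\qquad\beta(B_r(y))\le Cr^{n-1}.
\end{equation}

The positive functions $1\pm u$ solve linear Neumann problems whose coefficients
are controlled at scale $\eps$. The Harnack inequality and Schauder estimates
give
\begin{equation}\label{eq:pointwise}
\eps\abs{\nabla u}+\eps^2\abs{\nabla^2u}\le C(1-\abs u)\le C\sqrt{W(u)}.
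\end{equation}
So $W(u)$ changes by a factor of at most $C(L)$ over distances $L\eps$, and $e$
is comparable to $W(u)/\eps$. As the $\beta_i$ are bounded, it follows that
\begin{equation}\label{eq:slice}
\int_{\{t=s\}}e_i\le C(L)\quad\text{for }0\le s\le L\eps_i.
\end{equation}

The index bound is used in the following form, which goes back to Pitts.

\begin{lem}\label{lem:annuli}
For every $x\in M$ there is $r_x>0$ such that $(u_i)$ is eventually stable in
$M\cap B_{r_x}(x)\setminus\{x\}$.
\end{lem}

\begin{proof}
Otherwise, by a diagonal argument, for every $r$ there is $\rho<r$ such that
$u_i$ is unstable in $B_r(x)\setminus\overline B_\rho(x)$ for all large $i$. This
yields $k+1$ disjoint annuli in each of which $u_i$ is unstable for large $i$,
contrary to (C).
\end{proof}

\begin{lem}[cf.\ \cite{SZ98,Ton05}]\label{lem:SZ}
If $\phi\in C^1(M)$ and $Q_i(\abs{\nabla u_i}\phi)\ge0$, then
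\begin{equation}\label{eq:SZ}
\int\big(\abs{\nabla\nu_i}^2+\Ric(\nu_i,\nu_i)\big)\phi^2\dd\mu_i
\le\int\abs{\nabla\phi}^2\dd\mu_i+2\sup\abs\II\,\beta_i(\phi^2).
\end{equation}
\end{lem}

\begin{proof}
Bochner's formula reads
\[
\tfrac12\Delta\abs{\nabla u}^2
=\abs{\nabla^2u}^2+\eps^{-2}W''(u)\abs{\nabla u}^2+\Ric(\nabla u,\nabla u),
\]
and the Neumann condition gives
$\frac12\pd_N\abs{\nabla u}^2=-\II(\nabla u,\nabla u)$. Moreover
$\abs{\nabla^2u}^2-\abs{\nabla\abs{\nabla u}}^2=\abs{\nabla\nu}^2\abs{\nabla u}^2$
where $\nabla u\ne0$, and $\nabla^2u=0$ almost everywhere else. Multiplying by
$\eps\phi^2$ and integrating by parts,
\[
Q_i(\abs{\nabla u}\phi)
=\int\big(\abs{\nabla\phi}^2-(\abs{\nabla\nu}^2+\Ric(\nu,\nu))\phi^2\big)\dd\mu_i
-\eps\int_{\pd M}\II(\nabla u,\nabla u)\phi^2.\qedhere
\]
\end{proof}

Let $P$ be the projection onto $\nu^\perp$, let $X$ be a smooth vector field, and
let $h=h(x,\nu(x))$ be a smooth function of the point and the normal. The field
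$Y=\eps\abs{\nabla u}^2h\,PX$, extended by zero to the critical set, is
Lipschitz. Since $P\nabla\abs{\nabla u}^2=2\abs{\nabla u}^2\nabla_\nu\nu$,
\begin{equation}\label{eq:div}
\Div Y=\eps\abs{\nabla u}^2\big(\nabla h\cdot PX+h\,\mathcal R\big),
\qquad\abs{\mathcal R}\le C\big(\abs X\abs{\nabla\nu}+\abs{\nabla X}\big).
\end{equation}
In Appendix~\ref{app:lsc} we deduce the next statement from this identity. It
applies both to $(u_i)$ and to its rescalings.

\begin{prop}\label{prop:lsc}
Consider Neumann solutions for smoothly converging metrics, whose varifolds
converge to $Z$. Let $G$ be an open set, which may cross the boundary, in which
$Z$ is a smooth hypersurface without boundary with locally constant multiplicity.
Suppose that $\sup_i\int_K\abs{\nabla\nu_i}^2\dd\mu_i<\infty$ and
$\beta_i(K)\to0$ for all compact $K\subset G$. Then
\[
\int\abs A^2\phi^2\dd\norm Z
\le\liminf_{i\to\infty}\int\abs{\nabla\nu_i}^2\phi^2\dd\mu_i
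\quad\text{for all }\phi\in C_c(G).
\]
\end{prop}

\subsection{Inner variations}
For a smooth vector field $X$ on $\Mh$ with flow $F_s$, let $\delta^2V(X)$ be the
second derivative at $s=0$ of the mass of $(F_s)_\#V$. Without boundary the
following formula is due to Le~\cite{Le11} and Gaspar~\cite{Gas20}.

\begin{lem}\label{lem:inner}
The sequence $Q_i(X\cdot\nabla u_i)$ is bounded. If $\beta$ vanishes on the
support of $X\cdot N$ in $\pd M$, then
\[
\lim_{i\to\infty}Q_i(X\cdot\nabla u_i)
=\delta^2V(X)+\int(\nabla_\nu X\cdot\nu)^2\dd V.
\]
\end{lem}

\begin{proof}
Extend $u$ smoothly to $\Mh$. Since $u$ is critical for all variations,
$Q_i(X\cdot\nabla u)$ is the second derivative at $s=0$ of the energy of
$u\circ F_{-s}$ in $M$. That energy equals $\int_{F_{-s}(M)}e^s$, with
\[
e^s=\Big(\frac\eps2\abs{\nabla u}^2a_s+\frac{W(u)}\eps\Big)J_s,
\qquad a_s(x,\nu)=\abs{(\mathrm dF_s)^{-T}\nu}^2,\quad J_s=\det\mathrm dF_s.
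\]
Writing dots for derivatives at $s=0$, we obtain
\[
Q_i(X\cdot\nabla u)=\int_M\ddot e+\int_{\pd M}\big(\Div(eX)-2\dot e\big)X\cdot N.
\]
We have $\abs{\dot e}+\abs{\ddot e}\le Ce$. The tangential derivatives of $e$ in
the last integral can be integrated by parts on $\pd M$, and
$\pd_Ne=-\eps\II(\nabla u,\nabla u)$. So the boundary term is at most
$C\beta_i(\spt(X\cdot N))$ in absolute value.

By Theorem~\ref{thm:known}(a), $\int_M\ddot e$ converges to the second derivative
of $\int\frac12(a_s+1)J_s\dd V$. The mass of $(F_s)_\#V$ is
$\int\sqrt{a_s}J_s\dd V$. It remains to note that
$\frac12(a_s+1)-\sqrt{a_s}=\frac12(\sqrt{a_s}-1)^2$, and that $\sqrt{a_s}$ has
derivative $-\nabla_\nu X\cdot\nu$ at $s=0$.
\end{proof}

\subsection{Vanishing of the energy on the boundary}
The next proposition is related to the stationarity across the touching set
proved in~\cite{LPS26}. We give an independent proof, whose main step is the
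Cauchy--Schwarz inequality for the form $Q_i$.

\begin{prop}\label{prop:beta}
Let $(u_i)$ be eventually stable in $G$. Suppose that for every compact
$K\subset G$, the essential supremum of $\gamma$ with respect to $V$ over
$K\cap\{0<t\le\rho\}$ tends to zero with $\rho$. Then $\beta(G)=0$.
\end{prop}

\begin{proof}
We work along the stable subsequence. Let $\phi\in C_c^\infty(G\cap\pd M)$,
extended to be independent of $t$. Let $\chi$ be a smooth cutoff equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$, and let $\rho$ be so small that
$K=\spt\phi\times[0,2\rho]\subset G$. Write $\nabla'$ and $\Delta'$ for the
gradient and Laplacian on the level sets of $t$, so that
$\abs{\nabla'u}=\gamma\abs{\nabla u}$.

\emph{Step 1.} For every such $\phi$ and every $L$,
\begin{equation}\label{eq:step1}
\sup_{0\le s\le L\eps_i}\int_{\{t=s\}}\phi^2\eps_i\abs{\nabla'u_i}^2\to0.
\end{equation}
Integrate \eqref{eq:div} over $\{t>s\}$, with $X=\nabla t$ and
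$h=\phi^2\chi(t/\rho)\gamma^2$. As $\abs{P\nabla t}=\gamma$, for $s<\rho$ we get
\[
\int_{\{t=s\}}\phi^2\gamma^4\eps\abs{\nabla u}^2
\le\frac C\rho\int_K\gamma^4\dd\mu_i+C\int_K\gamma\,(1+\abs{\nabla\nu})\dd\mu_i,
\]
with $C$ independent of $\rho$. By \eqref{eq:SZ}, the integrals
$\int_K\abs{\nabla\nu}^2\dd\mu_i$ are bounded uniformly in large $i$ and small
$\rho$. By \eqref{eq:layer}, $\gamma=0$ holds $V$-almost everywhere over $\pd M$,
and the upper limit of the right-hand side is at most
\[
C\operatorname*{ess\,sup}_{K\cap\{t>0\}}\gamma^2+C\rho^{1/2}.
\]
This tends to zero with $\rho$. The Cauchy--Schwarz inequality and
\eqref{eq:slice} allow us to replace $\gamma^4$ by $\gamma^2$ when $s\le L\eps$,
and \eqref{eq:step1} follows.

\emph{Step 2.} We show that
\begin{equation}\label{eq:step2}
\int_{\pd M}\phi^2\,\frac{W'(u_i)^2}{\eps_i}\to0.
\end{equation}
Fix $\rho$ and put
\[
\psi=\phi\,\chi(t/\rho)\,\pd_tu,\qquad\zeta=\phi\,\chi(t/\eps)\,W'(u).
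\]
Lemma~\ref{lem:inner} gives $Q_i(\psi)\le C$. Since $W'^2\le CW$ on $[-1,1]$,
\eqref{eq:slice} gives $Q_i(\zeta)\le C\int_{\{t<2\eps\}}e\le C\eps$. As $Q_i$ is
non-negative on the span of $\psi$ and $\zeta$, its bilinear form satisfies
$\abs{Q_i(\psi,\zeta)}\le C\eps^{1/2}$. On the other hand, $\pd_tu=0$ on $\pd M$,
so
\[
Q_i(\psi,\zeta)=\eps\int_M\zeta\big(-\Delta\psi+\eps^{-2}W''(u)\psi\big)
-\eps\int_{\pd M}\phi^2W'(u)\,\pd_t^2u.
\]
Differentiating \eqref{eq:AC} shows that the bracket is bounded by
$C(\abs{\nabla u}+\abs{\nabla^2u})$. By \eqref{eq:pointwise} the first term is
thus at most $C\int_{\{t<2\eps\}}e\le C\eps$ in absolute value. On $\pd M$ the
equation reads $\pd_t^2u=\eps^{-2}W'(u)-\Delta'u$. Integrating by parts on
$\pd M$, we find
\[
\int_{\pd M}\phi^2\frac{W'(u)^2}\eps
\le C\eps^{1/2}+C\int_{\pd M}\phi^2\eps\abs{\nabla'u}^2+C\eps\,\beta_i(\pd M).
\]
Now \eqref{eq:step2} follows from Step 1.

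\emph{Step 3.} Let $T_i=\{y\in\pd M\cap\spt\phi:\abs{u_i(y)}\le1/2\}$. We claim
that there are $L,c>0$ such that, for large $i$,
\begin{equation}\label{eq:step3}
\int_{M\cap B_{L\eps_i}(y)}\abs{\nabla'u_i}^2\ge c\,\eps_i^{n-1}
\quad\text{for all }y\in T_i.
\end{equation}
If not, rescaling by $\eps_i$ produces in the limit a stable solution on
$\RR^{n+1}_+$ of the form $v(t)$, with $v''=W'(v)$, $v'(0)=0$ and
$\abs{v(0)}\le1/2$. Using slowly varying cutoffs in the other variables, we see
that $v$ is stable on $(0,\infty)$. But $v$ is either zero or periodic. In the
first case it is unstable because $W''(0)<0$. In the second it is unstable
because $v'$ solves the linearised equation and has infinitely many zeros. This
proves \eqref{eq:step3}.

Integrate \eqref{eq:step3} over $T_i$ and apply Step 1 with a cutoff equal to $1$
near $\spt\phi$. This gives $\eps_i^{-1}\calH^n(T_i)\to0$. Outside $T_i$ we have
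$\phi^2W(u_i)\le C\phi^2W'(u_i)^2$ on $\pd M$. Together with \eqref{eq:step1} and
\eqref{eq:step2}, this shows that $\beta_i(\phi^2)\to0$.
\end{proof}

\subsection{Blow-ups along the boundary}
Let $R$ be the reflection of $\RR^{n+1}$ across $\{t=0\}$, and put
$\Vt_{y,r}=V_{y,r}+R_\#V_{y,r}$. Let $\calB$ be the set of all limits of
$\Vt_{y_j,r_j}$ with $y_j\in\pd M$ and $r_j\to0$. The centres $y_j$ are allowed
to move. By \eqref{eq:mass}, $\calB$ is compact and its elements have uniformly
bounded mass ratios at the origin. It is invariant under dilations. It is also
invariant under horizontal translations, since the transition maps between
rescaled Fermi charts converge to isometries.

\begin{prop}\label{prop:blowup}
Every $Z\in\calB$ is an admissible stationary integral varifold in $\RR^{n+1}$.
\end{prop}

\begin{proof}
Write $Z=Z^++R_\#Z^+$ with $Z^+=\lim V_{y_j,r_j}$. By \eqref{eq:mass} and
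\eqref{eq:beta}, Allard's compactness theorem~\cite[\S42]{Sim83} applies (after
an isometric embedding of $\Mh$), so $Z^+$ is integral. It is stationary with
free boundary in $\RR^{n+1}_+$, so $Z$ is stationary.

We may assume that $y_j\to x$, and that the position of $x$ in the rescaled
charts converges to a point $\xi_0\in\{t=0\}$ or to infinity. Take the
subsequence given by Lemma~\ref{lem:annuli} at $x$. Choosing $i=i(j)$ in it large
enough, we obtain rescaled solutions $v_j=u_{i(j)}\circ\Phi_{y_j}(r_j\,\cdot)$
whose varifolds converge to $Z^+$, whose discrepancies tend to zero in
$L^1_{\mathrm{loc}}$, and which are eventually stable in
$\RR^{n+1}_+\setminus\{\xi_0\}$. In the rescaled metrics $\Ric$ and $\II$ tend to
zero, and \eqref{eq:trace} holds with a uniform constant. Therefore
\eqref{eq:SZ} gives
\begin{equation}\label{eq:SZlimit}
\limsup_{j\to\infty}\int\abs{\nabla\nu_j}^2\phi^2\dd\mu_j
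\le\int\abs{D\phi}^2\dd\norm{Z^+}
\quad\text{for }\phi\in C_c^1(\RR^{n+1}\setminus\{\xi_0\}),
\end{equation}
where $\nu_j$ and $\mu_j$ now refer to $v_j$.

\emph{Stability.} By Proposition~\ref{prop:lsc} in $\{t>0\}\setminus\sing Z$, the
left-hand side of \eqref{eq:SZlimit} is at least
$\int_{\reg Z\cap\{t>0\}}\abs A^2\phi^2\dd\norm Z$. Add the same inequality for
$\phi\circ R$, and note that $A=0$ almost everywhere on $\reg Z\cap\{t=0\}$. We
get
\[
\int_{\reg Z}\abs A^2\phi^2\dd\norm Z\le\int\abs{D\phi}^2\dd\norm Z.
\]
Extending functions on $\reg Z$ with zero normal derivative gives
\eqref{eq:stable}.

\emph{Junctions.} In $\{t>0\}$, and so in $\{t<0\}$, the varifold $Z$ is
admissible by Theorems~\ref{thm:known}(b) and~\ref{thm:Wic}(b). The tangent cones
of $Z$ at points of $\{t=0\}$ belong to $\calB$. It is therefore enough to show
that $Z$ itself is not a junction.

Suppose it is. Its axis has dimension $n-1\ge1$, so we can choose a cylinder
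$B^{n-1}_{\ell}\times B^2_{\ell}$ around the axis whose closure misses $\xi_0$.
The even extension of $v_j$ is $C^2$, because $\pd_tv_j=0$ on $\{t=0\}$. Put
$w_j=\Psi(v_j)$, where $\Psi'=\sqrt{2W}$. Since the discrepancies vanish, the
varifolds with weight $\abs{Dw_j}$ and Euclidean normal
$\bar\nu_j=Dw_j/\abs{Dw_j}$ converge to $Z$. We have
$\abs{D\bar\nu_j}\le C(1+\abs{\nabla\nu_j})$. By the Cauchy--Schwarz inequality
and \eqref{eq:SZlimit}, for $\rho\le\ell$,
\[
\limsup_{j\to\infty}\int_{B^{n-1}_\ell\times B^2_\rho}\abs{D\bar\nu_j}\abs{Dw_j}
\le C\,\norm Z\big(\overline{B^{n-1}_\ell\times B^2_\rho}\big)^{1/2}\le C\rho^{1/2}.
\]
This contradicts Lemma~\ref{lem:junction}.
\end{proof}

The hyperplanes through the origin that are invariant under $R$ form two
families: $\calP_\parallel$, which consists of the horizontal hyperplane, and
$\calP_\perp$, which consists of the vertical ones. Let $\calP$ be either family.
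With $\chi$ as above, define the \emph{excess}
\[
\Ex_\calP(Z,s)=\min_{P\in\calP}\ s^{-n}\int\chi(\abs x/s)\abs{S-P}^2\dd Z(x,S),
\]
where hyperplanes are identified with their projections. It is continuous in
$(Z,s)$. If it vanishes and $Z$ is stationary and integral, then $Z$ is invariant
in $B_s$ under translations along $P$. So it is there a locally finite sum of
hyperplanes parallel to $P$.

\begin{lem}\label{lem:decay}
There are $0<\delta<1<K_0$ such that if $Z\in\calB$ and
$\Ex_\calP(Z,1)\le\delta$, then $\Ex_\calP(Z,s)\le K_0s$ for all $s\in(0,1]$.
\end{lem}

\begin{proof}
Let $P_0\in\calP$ attain the minimum at scale $1$. If $\delta$ is small, then
every point of $\spt\norm Z\cap B_{1/4}$ lies on a graph over $P_0\cap B_{1/2}$
that is contained in $\reg Z$ and has gradient at most $1/10$ and Hessian at most
$1$; two such graphs are equal or disjoint. This follows by contradiction from
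the compactness of $\calB$, the preceding observation,
Proposition~\ref{prop:blowup} and Theorem~\ref{thm:Wic}(b).

Let $s$ be small. The difference of two graphs that meet $B_{2s}$ has a sign, has
bounded Hessian, and is $O(s)$ at the origin. Its gradient there is therefore
$O(s^{1/2})$. So any two tangent planes of $Z$ in $B_{2s}$ differ by at most
$Cs^{1/2}$. Applied to a point and its mirror image, this shows that they all lie
within $Cs^{1/2}$ of one hyperplane $P$ invariant under $R$. As $P$ is close to
$P_0$, it belongs to the same family $\calP$. The mass bound now gives
$\Ex_\calP(Z,s)\le Cs$. For $s$ bounded away from zero the mass bound alone
suffices.
\end{proof}

\section{Proof of the main theorem (Theorem A)}\label{sec:proof}

We first single out the boundary points where $V$ is flat, then prove that they
are regular, and then estimate the set of remaining points. The spectral bound
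comes last.

\subsection{Flat boundary points}
Put $\Ex_\calP(y,r)=\Ex_\calP(\Vt_{y,r},1)$. This is independent of the basis
chosen at $y$, and continuous in $y$. Let $\kappa=\delta/(2K_0)$.

\begin{claim}\label{cl:persist}
There is $r_0>0$ such that if $y\in\pd M$, $r\le r_0$ and
$\Ex_\calP(y,r)\le\delta$, then $\Ex_\calP(y,\kappa r)\le\delta$.
\end{claim}

\begin{proof}
Otherwise there is $Z\in\calB$ with $\Ex_\calP(Z,1)\le\delta$ and
$\Ex_\calP(Z,\kappa)\ge\delta$. But Lemma~\ref{lem:decay} gives
$\Ex_\calP(Z,\kappa)\le\delta/2$.
\end{proof}

Define the relatively open sets
\[
\Omega_\calP=\{y\in\pd M:\Ex_\calP(y,r)<\delta\text{ for some }r\le r_0\},
\]
and write them as $\Omega_\parallel$ and $\Omega_\perp$ for the two families.

\begin{claim}\label{cl:flat}
Let $y\in\Omega_\calP$.
\begin{enumerate}[label=(\alph*)]
\item If $y_j\to y$, $r_j\to0$ and $\Vt_{y_j,r_j}\to Z$, then $Z$ is a finite sum
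of hyperplanes parallel to one element of $\calP$.
\item If $x_j\in\spt\norm V\setminus\pd M$ and $x_j\to y$, then $x_j\in\reg V$
for large $j$. The value of $\gamma$ at the tangent plane at $x_j$ tends to $0$
if $\calP=\calP_\parallel$, and to $1$ if $\calP=\calP_\perp$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) There is $r\le r_0$ with $\Ex_\calP(y_j,r)<\delta$ for all large $j$. By
Claim~\ref{cl:persist}, $\Ex_\calP(y_j,\kappa^mr)\le\delta$ for all $m\ge0$.
Passing to the limit, every interval $[L,L/\kappa]$ contains some $L'$ with
$\Ex_\calP(Z,L')\le\delta$. Lemma~\ref{lem:decay}, applied to a dilation of $Z$,
gives $\Ex_\calP(Z,s)\le K_0s/L$ for $s\le L$. Letting $L\to\infty$, we see that
the excess vanishes at all scales. The number of hyperplanes is finite by the
mass bound.

(b) Let $r_j=t(x_j)$, and let $y_j$ be the point of $\pd M$ closest to $x_j$. By
Lemma~\ref{lem:annuli} at $y$ and Theorem~\ref{thm:known}(b), $V_{y_j,r_j}$ is
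admissible in the ball of radius $1/2$ around $(0,1)$ for large $j$. Now apply
(a) and Theorem~\ref{thm:Wic}(b) to an arbitrary subsequence.
\end{proof}

\subsection{Regularity of \texorpdfstring{$V$}{V}: proof of (i)}

\begin{claim}\label{cl:tangent}
We have $\beta(\Omega_\parallel)=0$, and every point of
$\Omega_\parallel\cap\spt\norm V$ is regular of type (a).
\end{claim}

\begin{proof}
Let $x\in\Omega_\parallel$. Take a ball $B\subset\Mh$ around $x$, of radius less
than $r_x$, with $\overline B\cap\pd M\subset\Omega_\parallel$. By
Claim~\ref{cl:flat}(b), Proposition~\ref{prop:beta} applies in
$M\cap B\setminus\{x\}$. By \eqref{eq:beta} the measure $\beta$ has no atoms, so
$\beta(B)=0$ and $V$ is stationary in $B$.

We check that $V$ is admissible in $B$, as a varifold in $\Mh$. Since
$\beta_i\to0$ locally in $B$, the boundary term in \eqref{eq:SZ} disappears in
the limit, and Proposition~\ref{prop:lsc} applies in
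$B\setminus(\sing V\cup\{x\})$. For test functions with zero normal derivative
this gives \eqref{eq:stable}, first away from $x$ and then in $B$. There are no
junctions at points of $B\setminus\pd M$, by Theorem~\ref{thm:known}(b). At
points of $B\cap\pd M$, every tangent cone is supported on the tangent plane of
$\pd M$, by Claim~\ref{cl:flat}(a). So $V$ is admissible in $B$, and it is
regular at $x$ by Theorem~\ref{thm:Wic}.
\end{proof}

\begin{claim}\label{cl:orth}
Every point of $\Omega_\perp\cap\spt\norm V$ is regular of type (b).
\end{claim}

\begin{proof}
At $\norm V$-almost every point of $\pd M$ the blow-up of $V$ is a non-zero
multiple of the horizontal hyperplane, because $V$ is rectifiable. Hence
$\norm V(\Omega_\perp)=0$ by Claim~\ref{cl:flat}(a).

Let $x\in\Omega_\perp\cap\spt\norm V$. Since the density at $x$ exists, every
blow-up at $x$ has constant mass ratios. By Claim~\ref{cl:flat}(a) it is then a
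multiple of a single vertical half-hyperplane through the origin. Choose
$r_j\to0$ with $V_j:=V_{x,r_j}\to q\abs H$ for such a half-hyperplane $H$. We
work in the rescaled charts and metrics, with $j$ large.

\emph{Splitting into sheets.} By Claim~\ref{cl:flat}(b),
$\Sigma_j=\spt\norm{V_j}\cap\{t>0\}\cap B_4$ is smooth and satisfies
$\gamma=\abs{\nabla^{\Sigma_j}t}\ge1/2$. Moreover, for fixed $j$, $\gamma\to1$
uniformly as $t\to0$. By Theorem~\ref{thm:Wic}(b), and after passing to a
subsequence, $\Sigma_j\cap B_3\cap\{t>1/10\}$ consists of $m\le q$ disjoint
graphs, each converging smoothly to $H$.

The flow of $\nabla^{\Sigma_j}t/\gamma^2$ has speed at most $2$ and raises $t$ at
unit rate. In time $1/5$ it takes each point of $\Sigma_j\cap B_1$ to one of the
$m$ graphs. Let $\Sigma_j^l$ be the set of points taken to the $l$-th graph. By
continuity of the flow, $\Sigma_j^l$ is a union of components of
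$\Sigma_j\cap B_1$. In $B_1\cap\{t>1/10\}$ it coincides with the $l$-th graph.

\emph{Each sheet is stationary.} Fix $j$ and $l$, write $\Sigma=\Sigma_j^l$, and
let $X$ be a vector field supported in $B_1$ and tangent to $\{t=0\}$. Since
$\Sigma$ is minimal and properly embedded in $B_1\cap\{t>0\}$,
\[
\Big|\int_\Sigma(1-\chi(t/\rho))\Div_\Sigma X\Big|
\le\frac C\rho\int_{\Sigma\cap\{t<2\rho\}}\abs{\nabla^\Sigma t\cdot X}.
\]
Here $\abs{\nabla^\Sigma t\cdot X}\le\abs{\nabla t\cdot X}+\sqrt{1-\gamma^2}\,\abs X$
tends to zero uniformly as $t\to0$. Also
$\calH^n(\Sigma\cap\{t<2\rho\})\le C\rho$, by \eqref{eq:layer} and
$\gamma\ge1/2$. Letting $\rho\to0$ shows that $\abs{\Sigma_j^l}$ is stationary
with free boundary in $B_1$.

\emph{Conclusion.} Any limit of $\abs{\Sigma_j^l}$ is at most $q\abs H$ and is
stationary in $B_1\cap\{t>0\}$. By the constancy theorem it is a constant
multiple of $\abs H$. The multiple is one, as we see in $\{t>1/10\}$. Fix a large
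$j$. By Theorem~\ref{thm:GJ}, every sheet whose closure contains the origin is
smooth there and meets the boundary orthogonally.

These sheets have a common tangent half-hyperplane at the origin, because each
blow-up of $V$ at $x$ is supported on only one. If there were two of them, they
would be graphs over a common half-disc, disjoint for $t>0$. Their difference
would then be a positive solution of a linear elliptic equation that vanishes
together with its gradient at the origin. This contradicts the Hopf boundary
point lemma. So near $x$ the support of $V$ is a single smooth sheet, on which
the multiplicity is constant by the constancy theorem.
\end{proof}

It remains to estimate the closed set
$F=\pd M\setminus(\Omega_\parallel\cup\Omega_\perp)$. We follow Federer's
argument.

\begin{claim}\label{cl:dim}
$\dimh F\le n-7$.
\end{claim}

\begin{proof}
Let $x\in\pd M$ and $\Vt_{x,r_j}\to Z$. Suppose that $y_j\in F$ and that the
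positions of $y_j$ in the rescaled charts converge to $\xi$. We show that
$\xi\in\sing Z$. If not, then near $\xi$ the varifold $Z$ is either zero, or
smooth with a tangent plane at $\xi$ that is invariant under $R$. In both cases
$\Ex_\calP(Z-\xi,s)<\delta$ for a small $s$ and one of the families $\calP$.
Since $\Vt_{y_j,r_j}\to Z-\xi$ for suitable bases, we get
$\Ex_\calP(y_j,sr_j)<\delta$ for large $j$. This contradicts $y_j\in F$.

By Proposition~\ref{prop:blowup} and Theorem~\ref{thm:Wic}(a),
$\dimh\sing Z\le n-7$. If $n\le6$, then taking $y_j=x$ shows that $F$ is empty.
If $n\ge7$, suppose that $\calH^\sigma(F)>0$ for some $\sigma>n-7$. Then there
are $x\in F$ and $r_j\to0$ with
$\calH^\sigma_\infty(F\cap B_{r_j}(x))\ge c\,r_j^\sigma$ for some $c>0$,
see~\cite[\S3]{Sim83}. The content $\calH^\sigma_\infty$ is upper semicontinuous
under Hausdorff convergence of compact sets. So $\calH^\sigma_\infty(\sing Z)>0$
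for a limit $Z$ of $\Vt_{x,r_j}$, a contradiction.
\end{proof}

Claims~\ref{cl:tangent} and~\ref{cl:orth} give $\sing V\cap\pd M\subset F$. With
Claim~\ref{cl:dim} and Theorem~\ref{thm:known}(b), this proves Theorem~A(i).

\subsection{Spectrum and index of \texorpdfstring{$V$}{V}: proof of (ii)}
Let $\Sigma=\reg V$, and let $X$ be a smooth normal section with compact support
in $U\cap\Sigma$. We extend it to a smooth vector field $\widehat X$ on $\Mh$,
whose support meets $M$ only in $U\setminus\sing V$, such that
\begin{enumerate}[label=(\arabic*)]
\item $\nabla_\nu\widehat X\cdot\nu=0$ on $\Sigma$;
\item $\widehat X$ is tangent to $\pd M$ near $\pd\Sigma$, and outside a compact
subset of $\Omega_\parallel$.
\end{enumerate}
By a partition of unity on $\Sigma$ we may assume that $X=f\nu$ has small
support. Extend $\nu$ to a unit vector field $\bar\nu$, which we take tangent to
$\pd M$ if we are near $\pd\Sigma$. Extend $f$ to be constant along the flow
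lines of $\bar\nu$, cut it off away from $\Sigma$, and put $\widehat X=f\bar\nu$.
Then (1) holds because $\abs{\bar\nu}=1$. Property (2) holds because the touching
points lie in the open set $\Omega_\parallel$, as their excess tends to zero.

For a field that is normal along $\Sigma$, the second variation
formula~\cite[\S9]{Sim83} gives the interior integral in $B_V(X)$ plus
$\int\Div_\Sigma(\nabla_{\widehat X}\widehat X)\dd\norm V$. As $\Sigma$ is minimal
with conormal $N$, by (2) the last term equals
\[
\int_{\pd\Sigma}\nabla_{\widehat X}\widehat X\cdot N\,\theta\dd\calH^{n-1}
=-\int_{\pd\Sigma}\II(X,X)\,\theta\dd\calH^{n-1}.
\]
So $\delta^2V(\widehat X)=B_V(X)$. By (2) and Claim~\ref{cl:tangent}, $\beta$
vanishes on the support of $\widehat X\cdot N$. Lemma~\ref{lem:inner} and (1) now
give
\[
Q_i(\widehat X\cdot\nabla u_i)\to B_V(X),\qquad
\eps_i\int_M(\widehat X\cdot\nabla u_i)^2
=\int(\widehat X\cdot\nu_i)^2\dd\mu_i\to\int\abs X^2\dd\norm V.
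\]

Let $S$ be a $p$-dimensional space of such sections. Extending a basis, we may
take $X\mapsto\widehat X$ linear on $S$. The two limits above are then uniform on
the unit sphere of $S$. So for large $i$ the functions
$\widehat X\cdot\nabla u_i$ form a $p$-dimensional space, and
\[
\limsup_{i\to\infty}\lambda_p^i(U)
\le\max_{X\in S\setminus\{0\}}\frac{B_V(X)}{\int\abs X^2\dd\norm V}.
\]
Taking the infimum over $S$ proves the spectral bound. Hypothesis (C) says that
$\lambda^i_{k+1}(M)\ge0$, so $\lambda_{k+1}(M)\ge0$ and $\ind B_V\le k$. This
completes the proof of Theorem~A. \qed

\subsection{Min-max solutions: proof of Corollary B}
Gaspar and Guaraco~\cite{GG18} define min-max values $c_\eps(p)$ of the energy
over compact symmetric subsets of $H^1\setminus\{0\}$ of cohomological index at
least $p+1$. For small $\eps$ they obtain a critical point of energy $c_\eps(p)$
and Morse index at most $p$. This part of their argument is functional analytic,
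and applies unchanged in $H^1(M)$, where critical points solve \eqref{eq:AC}.

They also show on closed manifolds that $c_\eps(p)$ is comparable to
$p^{1/(n+1)}$ for small $\eps$. The upper bound for $M$ follows from that for
$\Mh$. Indeed, restriction to $M$ is odd and continuous and does not increase the
energy, so for small $\eps$ it maps their competitors to competitors in
$H^1(M)\setminus\{0\}$. Their lower bound uses only the energy in $p$ disjoint
balls of radius comparable to $p^{-1/(n+1)}$, which we may place in the interior
of $M$. So (A)--(C) hold with $k=p$, and $\norm V(M)$ is the limit of the
energies by Theorem~\ref{thm:known}(a). Theorem~A gives the rest. \qed

\appendix

\section{Semicontinuity of the second fundamental form}\label{app:lsc}

We prove Proposition~\ref{prop:lsc}. The argument is a variant of those
in~\cite{Ton05} and~\cite[Appendix~B]{Hie18}.

Work in a small open subset of $G$, where the unit normal of $Z$ extends to a
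smooth unit field $\bar\nu$. Let $X$ and $X'$ be compactly supported smooth
fields orthogonal to $\bar\nu$, and put $h=(\nu_i\cdot X')(\nu_i\cdot\bar\nu)$.
We integrate \eqref{eq:div}. The boundary term is bounded by $C\beta_i(\spt X)$,
which tends to zero.

By varifold convergence, $\nu_i\cdot X$ and $\nu_i\cdot X'$ tend to zero in
$L^2(\mu_i)$, while $\nabla\nu_i$ is bounded in $L^2(\mu_i)$. Every term
containing one of these two factors therefore disappears in the limit. What
remains is
\[
\int(\nu_i\cdot\bar\nu)\big(\nabla_X\nu_i\cdot X'+\nu_i\cdot\nabla_XX'\big)\dd\mu_i\to0.
\]
The integral of the second summand converges to
$\int\bar\nu\cdot\nabla_XX'\dd\norm Z$. Hence
\[
\int(\nu_i\cdot\bar\nu)\,\nabla_X\nu_i\cdot X'\dd\mu_i
\to\int\nabla_X\bar\nu\cdot X'\dd\norm Z.
\]
By linearity we may replace $X\otimes X'$ by any smooth compactly supported
$2$-tensor orthogonal to $\bar\nu$. Take an extension of $\phi^2A$, with $\phi$
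smooth, and sum over a partition of unity. The Cauchy--Schwarz inequality gives
\[
\int\phi^2\abs A^2\dd\norm Z\le\liminf_{i\to\infty}
\Big(\int\phi^2\abs{\nabla\nu_i}^2\dd\mu_i\Big)^{1/2}
\Big(\int\phi^2\abs A^2\dd\norm Z\Big)^{1/2}.
\]
Continuous $\phi$ are obtained by uniform approximation. \qed

\section{Level sets near a junction}\label{app:junction}

The idea of slicing the level sets by planes is due to Tonegawa and
Wickramasekera~\cite{TW12}. The version below uses no equation, and so applies to
reflected solutions.

\begin{lem}\label{lem:junction}
Let $w_j\in C^2(B^{n-1}_\ell\times B^2_\ell)$ and $\nu_j=Dw_j/\abs{Dw_j}$.
Suppose that the varifolds $\phi\mapsto\int\phi(x,\nu_j^\perp)\abs{Dw_j}$
converge to a finite sum $\sum_a\theta_a\abs{\RR^{n-1}\times\RR_+\tau_a}$, where
$\theta_a>0$ and the $\tau_a\in\RR^2$ are distinct unit vectors. Suppose also
that
\begin{equation}\label{eq:turning}
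\limsup_{j\to\infty}\int_{B^{n-1}_\ell\times B^2_\rho}\abs{D\nu_j}\abs{Dw_j}
\le C\rho^{1/2}\quad\text{for all }\rho\le\ell.
\end{equation}
Then the $\tau_a$ lie on one line.
\end{lem}

\begin{proof}
Suppose that $\tau_1$ and $\tau_2$ are not parallel. Fix $\eta>0$, small compared
with the angles between the $\tau_a$ and with the angle between the lines
$\RR\tau_1$ and $\RR\tau_2$. We choose $\rho$ below, much smaller still. For
$a\in\{1,2\}$ use coordinates $(z,p,q)\in\RR^{n-1}\times\RR\times\RR$, with
$\pd_p=\tau_a$.

Let $f$ be a smooth odd function on the unit sphere with $\abs f\le1$ and
$f(\pd_q)=1$, supported within angle $\eta$ of $\pm\pd_q$. Let $0\le\zeta\le1$ be
a smooth function supported in $(-\eta\rho,\eta\rho)$, with $\zeta(0)=1$. For
$\rho/2<p<\rho$ put
\[
m_j^a(z,p)=\int\zeta(q)f(\nu_j)\,\pd_qw_j\dd q.
\]
Varifold convergence gives $m_j^a\rightharpoonup\theta_a$. The functions
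$f(\nu_j)Dw_j$, extended by zero, are locally Lipschitz. For every coordinate $b$
among $z$ and $p$ we have, almost everywhere,
\[
\abs{\pd_b(f(\nu_j)\pd_qw_j)-\pd_q(f(\nu_j)\pd_bw_j)}\le C\abs{D\nu_j}\abs{Dw_j},
\]
because the terms with $\pd_b\pd_qw_j$ cancel. So $m_j^a$ is bounded in
$W^{1,1}_{\mathrm{loc}}$, and along a subsequence $m_j^a\to\theta_a$ almost
everywhere. Let
\[
K_j(z)=\int_{\{z\}\times B^2_{2\rho}}\abs{D\nu_j}\abs{Dw_j}.
\]
By Fubini's theorem, Fatou's lemma and \eqref{eq:turning}, there are $z$ and
$p_1,p_2\in(\rho/2,\rho)$ such that
\[
m_j^a(z,p_a)\to\theta_a\quad(a=1,2),\qquad\liminf_{j\to\infty}K_j(z)\le C'\rho^{1/2},
\]
with $C'$ independent of $\rho$. If $\rho$ is small enough, there is therefore an
index $j$ with
\begin{equation}\label{eq:count}
K_j(z)<\eta\,m_j^a(z,p_a)\quad\text{for }a=1,2.
\end{equation}

Consider the $C^2$ function $w=w_j(z,\cdot)$ of two variables. By Sard's theorem
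almost every value $s$ is regular. Let $\vartheta$ be the direction of the planar
gradient $Dw$. Then $\abs{D\vartheta}\abs{Dw}\le\abs{D\nu_j}\abs{Dw_j}$. By the
coarea formula, the total curvature $k(s)$ of $\{w=s\}\cap B^2_{2\rho}$ satisfies
$\int k(s)\dd s\le K_j(z)$. Let $n_a(s)$ be the number of points of the segment
$\{p=p_a,\ \abs q<\eta\rho\}$ at which $w=s$ and $f(\nu_j)\ne0$. The coarea
formula on this segment gives $m_j^a(z,p_a)\le\int n_a(s)\dd s$. By
\eqref{eq:count}, there is a regular value $s_a$ with $k(s_a)<\eta\,n_a(s_a)$.

At each of the points counted by $n_a(s_a)$, the level curve makes an angle at
most $\eta$ with $\tau_a$. Follow it in the direction of decreasing $p$, until
either this angle reaches $2\eta$ or $p=-\rho$. The resulting arcs are graphs
over $p$, are pairwise disjoint, and stay in $\{\abs q\le6\eta\rho\}$. An arc
that stops before $p=-\rho$ has total curvature at least $\eta$. Hence at least
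one arc reaches $p=-\rho$.

We have found two arcs of regular level curves of $w$ that cross $B^2_{\rho/2}$,
within distance $6\eta\rho$ of the diameters $\RR\tau_1$ and $\RR\tau_2$
respectively. As $\eta$ is small, they intersect, and their tangent lines at the
intersection differ. But both lines are the kernel of $Dw\ne0$ at that point, a
contradiction.
\end{proof}

\end{document}
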